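\documentclass[twoside,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\def\ra{\rightarrow}
\def\p{\partial}

\begin{document}

\title{Optimal pinching of the complex hyperbolic plane and the H\"older equivalence problem for the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal curvature pinching in the quasiisometry class of each negatively curved homogeneous manifold associated with the first Heisenberg group. For the complex hyperbolic plane it is $4/9$, rather than $1/4$. We also construct homeomorphisms from $\R^3$ onto the Heisenberg group that are locally H\"older with any prescribed exponent below $2/3$, so Gromov's upper bound is sharp. Both results come from diffeomorphisms that send the cosets of the center to almost horizontal curves.
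\end{abstract}

{\bf Keywords.} curvature pinching, quasiisometry, complex hyperbolic plane, Heisenberg group, H\"older equivalence.

{\small {\bf Mathematics Subject Classification (2020).} 53C20, 53C17, 20F65, 57K33.}

\section{Introduction}\label{intro}

This paper is about two problems of Gromov and Pansu. The first asks how well the curvature of a manifold can be pinched when its quasiisometry class is prescribed. The second asks for the best H\"older exponent of a homeomorphism from Euclidean space to a Carnot group. We solve the first for the manifolds associated with the three-dimensional Heisenberg group, and the second for that group itself.

Let $H$ be the three-dimensional Heisenberg group. Let $A$ be a derivation of its Lie algebra whose eigenvalues have positive real parts. These real parts have the form $a,\,b,\,a+b$ with $0<a\le b$. By Heintze's theorem \cite{H}, the group $G_A=H\rtimes_A\R$ carries negatively curved left invariant metrics. For $A=\operatorname{diag}(1,1,2)$, one of them is the metric of the complex hyperbolic plane. Put
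$$\kappa_A=\frac{a+2b}{2a}.$$
We write $K$ for sectional curvature.

\begin{Th}\label{main1}
{\rm (1)} For every $\kappa>\kappa_A$, the manifold $G_A$ has a complete Riemannian metric with $-\kappa^2\le K\le -1$ which is biLipschitz equivalent to the left invariant metrics.

{\rm (2)} If a complete simply connected Riemannian manifold with $-\kappa^2\le K\le -1$, $\kappa\ge1$, is quasiisometric to $G_A$, then $\kappa\ge\kappa_A$.
\end{Th}

The new statement is (1). Statement (2) is essentially due to Pansu \cite{P2}, \cite{P3}, and we include a short proof. Call a manifold \emph{$\tau$-pinched} if $-1\le K\le-\tau$. The case $A=\operatorname{diag}(1,1,2)$ reads as follows.

\begin{Th}\label{main2}
The supremum of the numbers $\tau$ for which some complete simply connected $\tau$-pinched manifold is quasiisometric to the complex hyperbolic plane equals $4/9$.
\end{Th}

Let $d_C$ be the Carnot metric on $H$, and let $d_g$ be the distance of a left invariant Riemannian metric $g$. The space $(H,d_g)$ is $\R^3$ with a metric locally biLipschitz to the Euclidean one.

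\begin{Th}\label{main3}
For every $\ep>0$ there are a homeomorphism $h:H\ra H$ and a constant $C$ such that
$$C^{-1}d_g(p,p')^{1+\ep}\le d_C(h(p),h(p'))\le C\,d_g(p,p')^{\frac23-\ep}$$
whenever $0<d_g(p,p')\le1$. Consequently, the supremum of the local H\"older exponents of homeomorphisms $\R^3\ra(H,d_C)$ is $2/3$.
\end{Th}

The last assertion uses Gromov's theorem \cite{G2} that no such homeomorphism has exponent greater than $2/3$.

The groups $G_A$ are studied in Xie's work \cite{X}. There the large scale geometry of $G_A$ is read from a foliation of the ideal boundary: the cosets of the slowest eigenspace of $A$ carry the rectifiable curves, these curves have positive modulus, and so a quasiisometry cannot destroy them. This mechanism is the obstruction in Theorem \ref{main1} (2). To show that there is no other obstruction, we construct better pinched metrics. Left invariant metrics are poorly pinched because of the fastest direction, the center of $H$. We change coordinates on the boundary so that the cosets of the center become horizontal curves, except inside very thin tubes. The precise result is the following. Here $\theta$ is the standard contact form of $H$, the vectors in $\ker\theta$ are called \emph{horizontal}, $Z$ is the unit central vector field, and $\Gamma$ is a fixed lattice.

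\begin{Th}\label{main4}
For every sufficiently small $\ep>0$ there is a constant $C$ with the following property. For all large $n$ there is a diffeomorphism $\Phi_n$ of $\Gamma\backslash H$, isotopic to the identity, such that
\begin{gather}
\|D\Phi_n\|\le C,\qquad |\theta(D\Phi_n Z)|\le C/n,\label{forward}\\
\|D\Phi_n^{-1}\|\le Cn^{1+\ep},\qquad \|D\Phi_n^{-1}|_{\ker\theta}\|\le Cn^{\ep}.\label{backward}
\end{gather}
\end{Th}

The pinching problem goes back to \cite{P1} and \cite{G1}. Using $L^p$-cohomology, Pansu \cite{P3} solved it for a family of groups $\R^m\rtimes\R$, where a left invariant metric is optimal. For complex hyperbolic manifolds, $1/4$ is known to be optimal in the presence of a group action. Hern\'andez \cite{He} and Yau--Zheng \cite{YZ} proved this for compact quotients, and Belegradek--Kapovitch \cite{BK} proved it for manifolds whose fundamental group contains a Heisenberg lattice. For homogeneous metrics see Eberlein--Heber \cite{EH}. Our metrics have no such symmetry. The optimality of $1/4$ in the whole quasiisometry class of the complex hyperbolic plane was announced in the preprint \cite{P4}. To our knowledge that argument was never published, and Theorem \ref{main2} contradicts its conclusion.

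The H\"older equivalence problem was posed in \cite{G2}. Smooth maps give the exponent $1/2$, which Gromov expected to be the best possible. The closest earlier result that we know is due to Wenger and Young \cite{WY}. They obtain maps of degree one with any exponent below $2/3$, but their maps are not homeomorphisms. We do not decide whether the extremal values in our theorems are attained, and we do not treat the higher Heisenberg groups.

Section \ref{prelim} fixes notation and recalls two facts on contact forms. Section \ref{model} describes a local model for a foliation by horizontal curves with a singular circle. In Section \ref{global} we insert this model into a contact structure on $\Gamma\backslash H$. In Section \ref{expanding} we prove Theorem \ref{main4} and use it to build expanding maps. Section \ref{lower} contains the lower bound on pinching, and Section \ref{proofs} completes the proofs.

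\section{Notation and standard facts}\label{prelim}

In this section we choose coordinates on $H$ and $G_A$ and state what we need from contact geometry.

We take $H=\C\times\R$, with coordinates $w=w_1+iw_2$ and $s$, and with product
$$(w,s)(w',s')=\Big(w+w',\ s+s'-\frac\pi2\im(\bar w w')\Big).$$
The form $\theta=ds+\frac\pi2(w_1dw_2-w_2dw_1)$ and the vector fields
$$X=\p_{w_1}+\frac\pi2w_2\p_s,\qquad Y=\p_{w_2}-\frac\pi2w_1\p_s,\qquad Z=\p_s$$
are left invariant, and $X,Y$ span $\ker\theta$. Let $g$ be the metric for which $X,Y,Z$ are orthonormal. The set $\Gamma=2\Z[i]\times2\pi\Z$ is a cocompact lattice. We put $M=\Gamma\backslash H$. The orbits of $Z$ in $M$ are circles of length $2\pi$.

A derivation $A$ as in the Introduction induces a real linear map $B$ of $\C$ and acts on the center by $\tr B$. Since $\tr B$ is not an eigenvalue of $B$, we can conjugate $A$ by an automorphism $(w,s)\mapsto(w,s+l(w))$, with $l$ linear, and assume that
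$$e^{tA}(w,s)=(e^{tB}w,\ e^{t(a+b)}s).$$
Multiplying $A$ by a positive number changes neither $G_A$ nor $\kappa_A$. So \emph{from now on $a=1\le b$}. As a Riemannian manifold, $G_A$ with a suitable left invariant metric is $H\times\R$ with the metric
\begin{equation}\label{GA}
dt^2+(e^{tA})^*g .
\end{equation}

We use Gray's theorem in the following form \cite[Theorem 2.2.2 and its proof]{Ge}. If $\alpha_t$, $0\le t\le1$, is a smooth path of contact forms, there is a unique time dependent vector field, tangent to $\ker\alpha_t$, whose local flow carries $\ker\alpha_0$ to $\ker\alpha_t$. By uniqueness, this field is invariant under every diffeomorphism that preserves all the plane fields $\ker\alpha_t$.

The next observation underlies Lutz's classification of invariant contact structures \cite{L}. Let $\Sigma$ be a surface and let $q$ be the coordinate on $\R$ or on $\R/2\pi\Z$. A $1$-form on the product is \emph{invariant} if it is preserved by the translations in $q$. It can then be written as $\alpha=k\,dq+\mu$, with a function $k$ and a $1$-form $\mu$ on $\Sigma$. We call $\{k=0\}\subset\Sigma$ the \emph{dividing set} of $\alpha$.

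\begin{Le}\label{lutz}
If $\alpha=k\,dq+\mu$ is an invariant contact form, then $0$ is a regular value of $k$. If two invariant contact forms have the same function $k$ and define the same orientation, then all their convex combinations are contact forms.
\end{Le}

\begin{proof}
We have $\alpha\wedge d\alpha=dq\wedge(k\,d\mu+\mu\wedge dk)$. This vanishes wherever $k$ and $dk$ both vanish, and it is linear in $\mu$.
\end{proof}

\section{A model for the singular circles}\label{model}

In this section we construct a map that sends a family of parallel lines to horizontal curves. It is singular along one circle. We then smooth it at scale $1/\nu$ and estimate the result.

We use coordinates $(q,u,v)$, with $u=r\cos\phi$ and $v=r\sin\phi$. To a complex function $f=f_1+if_2$ of $(u,v)$ we associate the form
$$\alpha_f=f_1\,dq+f_2\,du .$$
It annihilates $\p_v$, and
\begin{equation}\label{rotation}
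\alpha_f\wedge d\alpha_f=-(f_1\p_vf_2-f_2\p_vf_1)\,dq\wedge du\wedge dv .
\end{equation}
Thus $\alpha_f$ is a contact form wherever $f\ne0$ and $\p_v\arg f>0$. On $\R^2\setminus\{0\}$ define
\begin{equation}\label{deff}
f=r\cos\Theta(\phi)+i\,r^{1+\ep}\sin\Theta(\phi),\qquad \Theta(\phi)=\phi+3\sin\phi+\sin\phi\cos\phi .
\end{equation}

\begin{Le}\label{function}
For all sufficiently small $\ep>0$ the following hold:\newline
(1) $f$ has no zeros, and $\p_v\arg f>0$;\newline
(2) $f$ has winding number $1$ around the origin;\newline
(3) on $\{u\ge0\}\setminus\{0\}$, $\arg f$ has a continuous branch with values in $(-\frac{3\pi}2,\frac{3\pi}2)$;\newline
(4) $\cos\Theta$ has exactly two zeros on the circle. They are simple and lie in $(-\frac\pi2,\frac\pi2)$.
\end{Le}

\begin{proof}
We have $\Theta'=\cos\phi\,(3+2\cos\phi)$. So on $[-\frac\pi2,\frac\pi2]$ the function $\Theta$ increases from $-\frac\pi2-3$ to $\frac\pi2+3$. On $[\frac\pi2,\frac{3\pi}2]$ it decreases from $\frac\pi2+3$ to $\frac{3\pi}2-3$. Note that
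$$\frac\pi2<\frac{3\pi}2-3<\pi<\frac\pi2+3<\frac{3\pi}2 .$$
This gives (4). Statements (2) and (3) follow as well, since $f$ lies in the same quadrant as $e^{i\Theta}$.

Using $\p_vr=\sin\phi$ and $\p_v\phi=\cos\phi/r$, we find
$$f_1\p_vf_2-f_2\p_vf_1=r^{1+\ep}\big[\cos^2\phi\,(3+2\cos\phi)+\ep\sin\phi\,\sin\Theta\cos\Theta\big].$$
The first term in the bracket is nonnegative and vanishes only at $\phi=\pm\frac\pi2$. Near these two points $\sin\phi\sin\Theta\cos\Theta>0$. So the bracket is positive for small $\ep>0$, which proves (1).
\end{proof}

Fix such an $\ep$. Constants may depend on it. Let $\theta_0=dz-y\,dx$ on $\R^3$. A function on $\R^2\setminus\{0\}$ is \emph{homogeneous of degree $d$} if it is $r^d$ times a smooth function of $\phi$.

\begin{Le}\label{psi}
There is a diffeomorphism of $\Omega=\R\times(\R^2\setminus\{0\})$ of the form
$$\psi(q,u,v)=\big(q+\xi(u,v),\ y(u,v),\ z(u,v)\big)$$
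such that $\xi,y,z$ are homogeneous of degrees $1+\ep$, $1$, $2+\ep$, and $\psi^*\theta_0$ is a positive multiple of $\alpha_f$.
\end{Le}

\begin{proof}
By Lemma \ref{function} (4), there is a diffeomorphism $\phi\mapsto\tilde\phi$ of the circle such that $-\cos\tilde\phi/\cos\Theta(\phi)$ extends to a smooth positive function $e(\phi)$. Put
$$\tilde\psi(q,u,v)=\big(q,\ r\cos\tilde\phi,\ \pm r^{2+\ep}\sin\tilde\phi\big).$$
This is a diffeomorphism of $\Omega$. The invariant contact forms $e\,\alpha_f$ and $\tilde\psi^*\theta_0$ have the same coefficient of $dq$, namely $-r\cos\tilde\phi$. Choose the sign so that they define the same orientation. By Lemma \ref{lutz}, the segment between them consists of contact forms.

Consider the group of maps $(q,u,v)\mapsto(t^{1+\ep}q+q_0,\,tu,\,tv)$, where $t>0$ and $q_0\in\R$. Such a map multiplies every form of the segment by $t^{2+\ep}$, so it preserves Gray's vector field. The group acts freely and properly on $\Omega$, and the quotient is a circle. Hence the field is bounded for an invariant complete metric, and its flow exists up to time $1$. The time one map commutes with the group and pulls $\tilde\psi^*\theta_0$ back to a positive multiple of $\alpha_f$. Let $\psi$ be this map followed by $\tilde\psi$. Equivariance under the translations gives the stated form of $\psi$, and equivariance under the dilations gives the degrees.
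\end{proof}

The map $(y,z)$ is a diffeomorphism of $\R^2\setminus\{0\}$ that extends to a homeomorphism of $\R^2$. A smooth Jordan curve bounds a smooth disk, and diffeomorphisms of the circle extend over the disk. So there is a diffeomorphism $(y_1,z_1)$ of $\R^2$ that agrees with $(y,z)$ for $r\ge\frac12$. Let $\xi_1$ be a smooth function on $\R^2$ that agrees with $\xi$ for $r\ge\frac12$. For real $\nu\ge1$ set
$$(\xi_\nu,y_\nu,z_\nu)(u,v)=\big(\nu^{-1-\ep}\xi_1,\ \nu^{-1}y_1,\ \nu^{-2-\ep}z_1\big)(\nu u,\nu v),\qquad \psi_\nu=(q+\xi_\nu,\ y_\nu,\ z_\nu).$$
From now on $q$ and $x$ are taken modulo $2\pi$. Each $\psi_\nu$ is a diffeomorphism of $(\R/2\pi\Z)\times\R^2$. It depends smoothly on $\nu$ and equals $\psi$ for $r\ge\frac1{2\nu}$.

\begin{Le}\label{estimates}
There is a constant $C$ such that, for all $\nu\ge1$ and at all points with $r\le1$, we have in Euclidean norms
\begin{gather*}
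\|D\psi_\nu\|\le C,\qquad|\theta_0(D\psi_\nu\,\p_v)|\le C/\nu,\\
\|(D\psi_\nu)^{-1}\|\le C\nu^{1+\ep},\qquad\|(D\psi_\nu)^{-1}|_{\ker\theta_0}\|\le C\nu^\ep .
\end{gather*}
\end{Le}

\begin{proof}
Put $r_\nu=r+1/\nu$, and let $J_\nu$ be the Jacobian determinant of $(y_\nu,z_\nu)$. On all of $\R^2$ we have
\begin{gather*}
|y_\nu|\le Cr_\nu,\qquad|dy_\nu|\le C,\qquad|d\xi_\nu|\le Cr_\nu^{\ep},\\
|dz_\nu|\le Cr_\nu^{1+\ep},\qquad|J_\nu|\ge C^{-1}r_\nu^{1+\ep}.
\end{gather*}
For $\nu=1$ this follows from compactness of the unit disk and homogeneity outside it. The general case follows by scaling. The bound on $\|D\psi_\nu\|$ is now clear.

The function $\theta_0(D\psi_\nu\,\p_v)=\p_vz_\nu-y_\nu\p_v\xi_\nu$ vanishes for $r\ge1/\nu$, because $\alpha_f(\p_v)=0$. For $r\le1/\nu$ its absolute value is at most $C\nu^{-1-\ep}$.

Regard $(u,v)$ as a function of $(y,z)$ through the inverse of $(y_\nu,z_\nu)$. Cramer's rule gives
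$$|\p_y(u,v)|\le C,\qquad|\p_z(u,v)|\le Cr_\nu^{-1-\ep}\le C\nu^{1+\ep},\qquad|y\,\p_z(u,v)|\le Cr_\nu^{-\ep}\le C\nu^\ep .$$
The remaining component of $\psi_\nu^{-1}$ is $q=x-\xi_\nu(u,v)$, and $|d\xi_\nu|\le C$ for $r\le1$. Since $\ker\theta_0$ is spanned by $\p_y$ and $\p_x+y\p_z$, the last two estimates follow.
\end{proof}

\section{A contact structure tangent to the fibers outside four tubes}\label{global}

In this section we deform $\ker\theta$ to a contact structure on $M$ that contains $Z$ outside four thin tubes, and that is given by the model of Section \ref{model} inside them. The first step uses a theta function. It leaves exceptional tubes around four orbits of $Z$. The second step replaces these by tubes transverse to $Z$, which every orbit crosses quickly.

\begin{Le}\label{theta}
There are a smooth $\Gamma$-invariant function $F:H\ra\C$ and a number $0<\rho_0<\frac14$ such that:\newline
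(1) $ZF=2iF$ and $|(X+iY)F|\le|F|$;\newline
(2) $F(w,s)=0$ if and only if $w\in\Z[i]$;\newline
(3) $F(w,s)=we^{2is}$ for $|w|\le\rho_0$;\newline
(4) for each $\ell\in\Z[i]$, the left translation by some element $(\ell,s)$ preserves $F$.
\end{Le}

\begin{proof}
Let $\sigma$ be the Weierstrass sigma function of $\Z[i]$. It is entire and odd, its zeros are the lattice points, and $\sigma'(0)=1$. For $\ell\in\Z[i]$ it satisfies
$$\sigma(w+\ell)=\pm\sigma(w)e^{\pi\bar\ell(w+\ell/2)},$$
with the plus sign when $\ell\in2\Z[i]$. Put
$$F_0(w,s)=\sigma(w)\,e^{-\pi|w|^2/2}\,e^{2is}.$$
The left translation by $(\ell,0)$ multiplies $F_0$ by the sign above, and the translation by $(0,\frac\pi2)$ multiplies it by $-1$. So $F_0$ is $\Gamma$-invariant and satisfies (2) and (4). Since $X+iY=2\p_{\bar w}-\frac{i\pi}2w\,\p_s$, we have $(X+iY)F_0=0$.

Near $w=0$ write $F_0=we^{E(w)}e^{2is}$, where $E=O(|w|^2)$ and $dE=O(|w|)$. Multiply $E$ by a function of $w$ that is $0$ for $|w|\le\rho_0$, is $1$ for $|w|\ge2\rho_0$, and has gradient $O(1/\rho_0)$. For the modified function $F$ we get $|(X+iY)F|\le C\rho_0|F|$ on $\{|w|\le2\rho_0\}$, with $C$ independent of $\rho_0$. Take $\rho_0$ small, and transport the modification to the other zeros by the left translations that preserve $F_0$.
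\end{proof}

Let $V\subset M$ be the solid torus $\{|w|\le\rho_0\}$. The zero set of $F$ in $M$ consists of four circles. By Lemma \ref{theta} (4), each of them has a neighborhood identified with $V$ by a map preserving $F$, $\theta$ and $g$. \emph{Every construction in $V$ is to be repeated in these four disjoint copies.}

Put $\beta=\re(F\,dw)$. Then $\beta(Z)=0$. With ${\rm vol}=dw_1\wedge dw_2\wedge ds$ we compute
\begin{gather*}
\theta\wedge d\theta=\pi\,{\rm vol},\qquad\beta\wedge d\theta=0,\\
\theta\wedge d\beta=-\im\big((X+iY)F\big)\,{\rm vol},\qquad\beta\wedge d\beta=2|F|^2\,{\rm vol}.
\end{gather*}
Hence $\beta$ is a contact form where $F\ne0$. For each constant $c\neq0$, the form $\beta+c\,\theta$ is a contact form on all of $M$, because
\begin{equation}\label{positive}
\pi c^2-c\im\big((X+iY)F\big)+2|F|^2\ \ge\ \pi c^2-|c||F|+2|F|^2>0 .
\end{equation}
Let $\chi$ be a smooth nonincreasing function of $|w|$ on $V$, equal to $1$ near $w=0$ and to $0$ near $\p V$. Extend it by zero outside the copies of $V$, and put $\beta_c=\beta+c\chi\theta$.

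\begin{Le}\label{static}
If $c\ne0$ is small enough, then $\beta_c$ can be joined to $\theta$ or to $-\theta$ by a path of contact forms.
\end{Le}

\begin{proof}
Consider the segment from $\beta_c$ to $\beta+c\,\theta$. On the interior of $\{\chi=1\}$ it is constant. On the complement of this interior, which is compact, $\beta$ is a contact form and the segment is $C^1$-close to $\beta$. So the segment consists of contact forms. By (\ref{positive}), so does the segment from $\beta+c\,\theta$ to $c\,\theta$.
\end{proof}

The circle acts freely on $V$ by $(w,s)\mapsto(e^{-it}w,\,s+t)$, and this action preserves $\beta$ and $\beta_c$. Put $\omega=we^{is}$. In the coordinates $(\omega,s)$ the action is translation in $s$. So Lemma \ref{lutz} applies to invariant forms on $V$, and their dividing sets lie in the disk $\Sigma=\{|\omega|\le\rho_0\}$. The dividing set is the set of orbits on which the form vanishes.

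On $V\setminus\{w=0\}$ we also use the coordinates $(q,u,v)$ given by
$$w=\rho e^{iq},\qquad u=\rho-\rho_0/2,\qquad v=q+s,$$
with $q$ and $v$ taken modulo $2\pi$. Then $Z=\p_v$, $\omega=\rho e^{iv}$, and the circle acts by translations in $q$. For $j=1,2$ we have
\begin{equation}\label{ends}
\re(w^{j-1}e^{ijs}dw)=\alpha_{f^{(j)}},\qquad f^{(j)}=\rho^{j-1}(-\rho\sin jv+i\cos jv).
\end{equation}
The function $f^{(j)}$ satisfies $\p_v\arg f^{(j)}>0$ and has winding number $j$ along each circle $\{u={\rm const}\}$. For $j=2$ the form (\ref{ends}) is $\beta$. For $j=1$ it is an invariant contact form on all of $V$, including the axis $w=0$, and it annihilates $Z$. The model of Section \ref{model} lets us pass from one to the other.

\begin{Le}\label{moving}
There are a number $n_0$ and an invariant contact form $\alpha$ on $V$ with the following properties, where $N=\{u^2+v^2\le n_0^{-2}\}$:\newline
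(1) $\alpha=\beta$ near $\p V$;\newline
(2) $\alpha(Z)=0$ outside $N$;\newline
(3) $\ker\alpha=\ker\psi_{n_0}^*\theta_0$ on $N$;\newline
(4) the dividing set of $\alpha$ consists of two disjoint arcs.
\end{Le}

\begin{proof}
Start with the function $f$ of (\ref{deff}) on $\{|u|\le u_0,\ |v|\le1\}\setminus\{0\}$, where $u_0$ is small. Let $\Lambda_\pm$ be the branches of $\arg f$ near $(0,\pm1)$ that continue the branch in Lemma \ref{function} (3). If $u_0$ is small enough, then
$$\Lambda_+(u,1)<\Lambda_-(u,-1)+4\pi\qquad\text{for }|u|\le u_0 .$$
So we can extend $f$ over $1\le v\le2\pi-1$, smoothly and without zeros, in such a way that its argument increases with positive derivative from $\Lambda_+(u,1)$ to $\Lambda_-(u,-1)+4\pi$. We obtain a smooth function on $([-u_0,u_0]\times\R/2\pi\Z)\setminus\{0\}$. Its winding number along $\{u={\rm const}\}$ is $2$ for $u>0$. By Lemma \ref{function} (2), it is $1$ for $u<0$.

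For $u_0/2\le u\le u_0$, interpolate between logarithms of $f$ and $f^{(2)}$ with a cutoff function of $u$. The winding numbers agree, so the exponential of the result is periodic in $v$. The condition $\p_v\arg f>0$ is preserved. In the same way, interpolate between $f$ and $f^{(1)}$ for $-u_0\le u\le-u_0/2$. By (\ref{rotation}) and (\ref{ends}), we now have an invariant contact form $\alpha'$ on the complement of the circle $\{u=v=0\}$ in $V$. It annihilates $Z$ and equals $\beta$ near $\p V$. Near the missing circle it is the form defined by (\ref{deff}).

Choose $n_0$ so large that the last description holds on $N$. Near $\p N$, the form $\psi_{n_0}^*\theta_0$ is a positive multiple of $\alpha'$. Gluing the two forms with an invariant partition of unity gives a form $\alpha$ with properties (1)--(3).

To prove (4), let $D'\subset\Sigma$ be the dividing set of $\alpha'$ together with the point $\omega_0=\{u=v=0\}$. Away from $0$ and $\omega_0$ it is a smooth curve transverse to the circles $\{\rho={\rm const}\}$, since $\p_v\arg f>0$. Near $0$ it is the line $\im\omega=0$. By Lemma \ref{function} (4), near $\omega_0$ it consists of two branches, and $\rho$ increases along both as they leave $\omega_0$. Thus $D'$ is a compact topological $1$-manifold, and $\rho$ has no local maximum on its interior. So it has no closed component. Its boundary consists of the four points of $\p\Sigma$ where $\sin2v=0$. Hence $D'$ is a pair of disjoint arcs.

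The dividing set of $\psi_{n_0}^*\theta_0$ in $\R^2$ is $\{y_{n_0}=0\}$. This is a single embedded line, because $(y_{n_0},z_{n_0})$ is a diffeomorphism, and for $r\ge\frac1{2n_0}$ it agrees with the two rays $\{\cos\Theta=0\}$. Passing from $\alpha'$ to $\alpha$ therefore replaces one subarc of $D'$ by another arc with the same ends.
\end{proof}

Extend $\alpha$ by $\beta$ to a contact form on $M$.

\begin{Prop}\label{standard}
There is a diffeomorphism $\Phi$ of $M$, isotopic to the identity, with $D\Phi(\ker\alpha)=\ker\theta$.
\end{Prop}

\begin{proof}
In the coordinates $(\omega,s)$, the coefficient of $ds$ in $\beta_c$ is $\im\omega^2+c\chi(\rho)(1-\frac\pi2\rho^2)$. So the dividing set of $\beta_c$ is given by
$$\sin2v=-c\,\chi(\rho)\Big(\frac1{\rho^2}-\frac\pi2\Big).$$
The factor multiplying $-c$ decreases strictly from $+\infty$ until it reaches $0$, and then stays $0$. For $c>0$ the dividing set is therefore a pair of arcs, one in each quadrant where $\sin2v\le0$. For $c<0$ it is a pair of arcs in the other two quadrants. These are the only two ways of pairing four points of $\p\Sigma$ by disjoint arcs. Choose a small $c$ whose sign gives the same pairing as $\alpha$.

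The dividing sets of $\alpha$ and $\beta_c$ are now pairs of disjoint smooth arcs in a disk. They coincide near the boundary and have the same pairing. So there is an isotopy of $\Sigma$, fixed near $\p\Sigma$, that takes the first to the second. Let it act on the coordinate $\omega$ and keep $s$ fixed. This gives a diffeomorphism $\Phi'$ of $M$, isotopic to the identity, such that $\alpha$ and $\Phi'^*\beta_c$ are invariant on $V$ and have the same dividing set.

By Lemma \ref{lutz}, the ratio of their coefficients of $ds$ extends to a smooth nowhere vanishing function. It equals $1$ near $\p V$, so it is positive. After multiplying $\Phi'^*\beta_c$ by a positive function we may assume that the two coefficients are equal. Both forms equal $\beta$ near $\p V$ and outside the copies of $V$, so they define the same orientation. By Lemma \ref{lutz}, the segment between them consists of contact forms on $M$. Applying Gray's theorem to this segment and to the path of Lemma \ref{static} finishes the proof.
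\end{proof}

\section{Expanding maps with pinched derivative}\label{expanding}

In this section we shrink the tubes $N$ and compose the resulting maps with dilations.

\medskip
\noindent{\bf Proof of Theorem \ref{main4}.}
For $n\ge n_0$, the map $\psi_{n_0}^{-1}\circ\psi_n$ is a diffeomorphism of $N$ which is the identity near $\p N$. Letting $\nu$ run from $n_0$ to $n$ gives an isotopy from the identity to this map. Define
$$\Phi_n=\Phi\circ\psi_{n_0}^{-1}\circ\psi_n\ \text{ on the four copies of }N,\qquad\Phi_n=\Phi\ \text{ elsewhere}.$$
Then $\Phi_n$ is isotopic to the identity.

Outside the tubes, $\Phi_n$ does not depend on $n$. There $\alpha(Z)=0$, so $\theta(D\Phi_nZ)=0$. Hence (\ref{forward}) and (\ref{backward}) hold at these points and at their images.

On $N$ we have $\Phi_n=(\Phi\circ\psi_{n_0}^{-1})\circ\psi_n$. The map in parentheses is a fixed smooth embedding of the compact set $\psi_{n_0}(N)=\psi_n(N)$. By Lemma \ref{moving} (3) and Proposition \ref{standard}, it pulls $\theta$ back to a nowhere vanishing multiple of $\theta_0$. Since $Z=\p_v$, the four estimates follow from those of Lemma \ref{estimates}.
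\qed

\medskip
Lift the isotopy to $H$. We obtain a lift of $\Phi_n$, denoted by the same letter, which is joined to the identity through diffeomorphisms commuting with $\Gamma$. Put
$$T=2\log n,\qquad\delta=e^{TA/2},\qquad\Psi=\delta\circ\Phi_n\circ\delta,$$
and
$$\lambda_-=1-\ep,\qquad\lambda_+=b+\tfrac12+\ep=\kappa_A+\ep .$$

\begin{Prop}\label{pinchedmap}
If $n$ is large enough, then for every tangent vector $W$ of $H$,
$$e^{\lambda_-T}|W|\le|D\Psi\,W|\le e^{\lambda_+T}|W| .$$
\end{Prop}

\begin{proof}
In the frame $X,Y,Z$, the differential of $\delta$ is a constant block diagonal matrix. Its central block is $n^{1+b}$. Its horizontal block has norm at most $Cn^b\log n$, and the inverse of this block has norm at most $Cn^{-1}\log n$. The logarithms allow for a Jordan block in $B$.

By (\ref{forward}), all entries of $D\Phi_n$ are bounded, and the entry from $Z$ to $Z$ is $O(1/n)$. Up to a factor $C(\log n)^2$, the blocks of $D\Psi$ with respect to $\ker\theta\oplus\R Z$ are therefore bounded by
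$$\begin{pmatrix}n^b\cdot n^b&n^b\cdot n^{1+b}\\ n^{1+b}\cdot n^b&\ n^{1+b}\cdot n^{-1}\cdot n^{1+b}\end{pmatrix}.$$
So $\|D\Psi\|\le Cn^{1+2b}(\log n)^2$, which is at most $n^{2\lambda_+}$ for large $n$.

By (\ref{backward}), the map $D\Phi_n^{-1}\circ D\delta^{-1}$ has norm at most $Cn^{\ep-1}\log n$ on horizontal vectors. On $Z$ its norm is at most $Cn^{1+\ep}n^{-1-b}\le Cn^{\ep-1}$. Applying $D\delta^{-1}$ once more gives $\|D\Psi^{-1}\|\le Cn^{\ep-2}(\log n)^2$. This is at most $n^{-2\lambda_-}$ for large $n$.
\end{proof}

\section{The obstruction from the slow foliation}\label{lower}

In this section we prove Theorem \ref{main1} (2). Good pinching produces functions of finite $p$-energy that separate boundary points. On the other hand, for $p<\tr A$ the boundary value of such a function cannot vary along the cosets of the slowest direction of $A$. This is the degree one argument of \cite{P2}. The computation along the cosets is the one that gives them positive modulus in \cite{X}.

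\begin{Prop}\label{obstruction}
Let $M'$ be a complete simply connected manifold with $-\kappa^2\le K\le-1$, $\kappa\ge1$, and let $\varphi:G_A\ra M'$ be a quasiisometry. Then $1+2\kappa\ge2+2b$.
\end{Prop}

\begin{proof}
The ideal boundaries are homeomorphic, so $\dim M'=4$. We may assume that $\varphi$ is Borel. Suppose that there is a number $p$ with $1+2\kappa<p<2+2b$.

Fix $o\in M'$. Let $U:M'\ra T_oM'$ be a smooth map which, outside $B(o,1)$, assigns to each point the unit vector at $o$ pointing to it. Let $s_1\le s_2\le s_3$ be the singular values of the radial map from the unit sphere of $T_oM'$ to the sphere of radius $r$ about $o$. By Rauch's theorem they lie between $\sinh r$ and $\sinh(\kappa r)/\kappa$. For $r>1$ we have $\|dU\|=1/s_1$, and the volume density in polar coordinates is $s_1s_2s_3$. Hence
$$\int_{M'}\|dU\|^p\le C+C\int_1^\infty e^{(1-p+2\kappa)r}\,dr<\infty .$$

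For $x\in G_A$, let $\bar U(x)$ be the mean value of $U$ on $B(\varphi(x),1)$. For $h\in H$, the curve $t\mapsto(h,t)$, $t\ge0$, is a geodesic ray for (\ref{GA}), and different such rays diverge. Their images under $\varphi$ are quasigeodesic rays with different endpoints in $\p M'$. So the limit
$$U_\infty(h)=\lim_{t\ra+\infty}\bar U(h,t)$$
exists, and $U_\infty$ is injective on $H$.

Choose a nonzero horizontal element $X_1$ of the Lie algebra with $|e^{tA}X_1|\le e^t$ for all $t\ge0$. Put $m=\lceil e^t\rceil$. Then the points $(h,t)$ and $(h\exp(X_1/m),t)$ are at distance at most $1$. The manifold $M'$ has bounded geometry. So the Poincar\'e inequality on balls of a suitable fixed radius $D$ gives
$$|\bar U(h\exp(X_1/m),t)-\bar U(h,t)|^p\le C\,\mathcal E(h,t),\qquad\text{where }\ \mathcal E(x)=\int_{B(\varphi(x),D)}\|dU\|^p .$$
Preimages under $\varphi$ of balls of radius $D$ have uniformly bounded volume. Hence $\mathcal E$ is integrable on $G_A$, whose volume element is $e^{(2+2b)t}\,dh\,dt$. Now add $m$ consecutive steps along the coset $h\exp(\R X_1)$. Since the Haar measure of $H$ is right invariant, Minkowski's inequality gives
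$$I(t):=\int_H|\bar U(h\exp X_1,t)-\bar U(h,t)|^p\,dh\le Ce^{pt}\int_H\mathcal E(h,t)\,dh .$$
As $p<2+2b$, the function $I$ is integrable on $[0,\infty)$. So $I(t_k)\ra0$ along some sequence $t_k\ra\infty$. By Fatou's lemma, $U_\infty(h\exp X_1)=U_\infty(h)$ for almost every $h$. This contradicts injectivity.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

In this section we turn the map $\Psi$ of Section \ref{expanding} first into a Riemannian metric and then into a H\"older homeomorphism.

\medskip
\noindent{\bf Proof of Theorem \ref{main1}.}
Part (2) is Proposition \ref{obstruction}. We prove (1).

Fix a small $\ep>0$. Fix also a smooth function $\zeta:[0,1]\ra[0,1]$, equal to $0$ near $0$ and to $1$ near $1$, with $0\le\zeta'\le1+\ep$. Let $n$ be large. Define a smooth field $L$ of $g$-symmetric endomorphisms of $TH$ by
$$\Psi^*g=g(e^{2TL}\,\cdot\,,\cdot).$$
By Proposition \ref{pinchedmap}, the eigenvalues of $L$ lie in $[\lambda_-,\lambda_+]$. The field $L$ is invariant under the cocompact lattice $\Gamma'=\delta^{-1}(\Gamma)$. For $0\le t\le T$ put
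$$g_t=g\Big(\exp\big(2\lambda_-t+2T\zeta(t/T)(L-\lambda_-)\big)\,\cdot\,,\cdot\Big).$$
Near $t=0$ this is $e^{2\lambda_-t}g$, and near $t=T$ it is $e^{2\lambda_-(t-T)}\Psi^*g$. So the rule $g_{t+T}=\Psi^*g_t$ extends $g_t$ to a smooth family defined for all $t\in\R$. For $R\ge1$ consider the metric
$$\bar g=dt^2+R^2g_t$$
on $H\times\R$. The map $\iota(h,t)=(\Psi(h),t-T)$ is an isometry of $\bar g$. So it is enough to estimate the curvature on $H\times[0,T]$, where $\Gamma'$ acts isometrically and cocompactly.

The shape operator of the slices $H\times\{t\}$ is $S=\frac12g_t^{-1}\p_tg_t$. Thus
$$S=\lambda_-+\zeta'(t/T)(L-\lambda_-),\qquad\p_tS=T^{-1}\zeta''(t/T)(L-\lambda_-).$$
Both are $g_t$-symmetric. The eigenvalues of $S$ lie between $\lambda_-$ and
$$\lambda'=\lambda_-+(1+\ep)(\lambda_+-\lambda_-).$$
Fix $n$ so large that the eigenvalues of $\p_tS$ have absolute value at most $\ep/2$.

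We compute the curvature operator of $\bar g$ in the orthogonal splitting $(\p_t\wedge TH)\oplus\Lambda^2TH$. By the Riccati equation, its first diagonal block is $-(S^2+\p_tS)$. By the Gauss equation, the second is $-\Lambda^2S$ plus the curvature operator of $R^2g_t$, and the latter has norm $O(R^{-2})$. By the Codazzi equation, the off diagonal block is given by the covariant derivative of $S$ along the slice. Neither $S$ nor the connection of the slice depends on $R$, so this block has norm $O(R^{-1})$. These bounds are uniform by cocompactness. The eigenvalues of $S^2$ and of $\Lambda^2S$ lie in $[\lambda_-^2,\lambda'^2]$. So for large $R$,
$$-\lambda'^2-\ep\le K\le-\lambda_-^2+\ep .$$
As $\ep\ra0$ we have $\lambda_-\ra1$ and $\lambda'\ra\kappa_A$. Hence, for small $\ep$, a constant multiple of $\bar g$ satisfies $-\kappa^2\le K\le-1$.

It remains to compare $\bar g$ with (\ref{GA}). The map $\iota_A(h,t)=(\delta^2(h),t-T)$ is an isometry of (\ref{GA}). Let $\Phi^t$, $0\le t\le T$, be a smooth isotopy from the identity to $\Phi_n$ that commutes with $\Gamma$ and is stationary near both ends. On $H\times[0,T]$ put
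$$P(h,t)=(\delta^{-1}\Phi^t\delta(h),\ t).$$
On $H\times\{T\}$ we have $P\circ\iota=\iota_A\circ P$, since both sides send $(h,T)$ to $(\Psi(h),0)$. This relation extends $P$ to a diffeomorphism of $H\times\R$. On $H\times[0,T]$ the map $P$ commutes with $\Gamma'$. So there its differential, from $\bar g$ to (\ref{GA}), is bounded and has bounded inverse. The same bounds hold everywhere, because $\iota$ and $\iota_A$ are isometries. Thus $P_*\bar g$ is biLipschitz equivalent to (\ref{GA}), and in particular it is complete.
\qed

\medskip
Theorem \ref{main2} is the case $A=\operatorname{diag}(1,1,2)$, in which $\kappa_A^{-2}=4/9$.

\medskip
\noindent{\bf Proof of Theorem \ref{main3}.}
We follow Shub's construction of a conjugacy between expanding maps \cite{S}. Take $A=\operatorname{diag}(1,1,2)$, and fix $\ep$ and $n$ as in Proposition \ref{pinchedmap}. Constants may now depend on $n$. The automorphism $\Delta=\delta^2$ multiplies $d_C$ by $e^T$. Since $\Phi_n$ commutes with $\Gamma$, it moves points a bounded distance. So $d_C(\Psi(p),\Delta(p))\le C$ for all $p$.

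It follows that the homeomorphisms $h_k=\Delta^{-k}\Psi^k$ satisfy $d_C(h_{k+1}(p),h_k(p))\le Ce^{-kT}$. They converge uniformly to a continuous map $h$, and
\begin{equation}\label{shadow}
d_C(\Delta^kh(p),\Psi^k(p))\le C\qquad\text{for all }p\in H,\ k\ge0 .
\end{equation}
The map $h$ is onto. Indeed, for $p\in H$ the points $h_k^{-1}(p)$ form a bounded sequence, and $h$ sends any of its limit points to $p$.

Suppose that $d_g(p,p')\le e^{-k\lambda_+T}$ for some integer $k\ge0$. By Proposition \ref{pinchedmap}, we have $d_g(\Psi^k(p),\Psi^k(p'))\le1$. So these two points are also at bounded Carnot distance, and (\ref{shadow}) gives $d_C(h(p),h(p'))\le Ce^{-kT}$. Taking the largest such $k$, we obtain
$$d_C(h(p),h(p'))\le C\,d_g(p,p')^{1/\lambda_+}\qquad\text{if }d_g(p,p')\le1 .$$

Conversely, suppose that $d_C(h(p),h(p'))\le e^{-kT}$. By (\ref{shadow}) and the inequality $d_g\le d_C$, we have $d_g(\Psi^k(p),\Psi^k(p'))\le C$. Proposition \ref{pinchedmap} then gives $d_g(p,p')\le Ce^{-k\lambda_-T}$. Hence $h$ is injective, and
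$$d_g(p,p')\le C\,d_C(h(p),h(p'))^{\lambda_-}\qquad\text{if }d_C(h(p),h(p'))\le1 .$$
So $h$ is a homeomorphism. Here $\lambda_+=\frac32+\ep$ and $\lambda_-=1-\ep$, and $\ep$ is arbitrarily small. The theorem follows.
\qed

\end{document}
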